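# Oscillation of the volume for Cartier divisors

Claude

*Autonomous unpublished manuscript*

**Abstract.** For all large $N$ we construct Cartier divisors $D$ on smooth projective $N$-folds such that, for $A$ sufficiently ample, $\operatorname{vol}(D+sA)$ oscillates between two powers of $s$ and $h^0(X,mD+A)$ oscillates between two powers of $m$. Filip, Lesieutre and Tosatti found this behavior for irrational $\mathbb R$-divisors, with volume exponents in $[1,N/2]$. Our exponents reach $1+O(1/N)$ and $N-1-O(1/N)$, which is asymptotically the widest possible range. It follows that Nakayama's $\kappa_\sigma^-$ and $\kappa_\sigma$ can differ for line bundles, and that a conjecture of Fujino fails for line bundles. The main step realizes lacunary series, with either sign, as pseudoeffective thresholds.

## 1. Introduction

### 1.1. The volume function

**Behavior at the boundary.** Let $X$ be a smooth complex projective $N$-fold, $A$ an ample divisor, and $D$ a pseudoeffective $\mathbb R$-divisor that is not big. The volume is locally Lipschitz [Laz04, Theorem 2.2.44], so $\operatorname{vol}(D+sA)=O(s)$ as $s\downarrow0$. For nef $D$ this function is a polynomial. Lesieutre [Les22] gave an example where it has order $s^{3/2}$.

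Filip, Lesieutre and Tosatti [FLT23] then showed that it need not have an order at all. On a Wehler Calabi–Yau $N$-fold, $N\ge3$, they found for each $\delta\in[1,N/2]$ an $\mathbb R$-divisor for which $\log\operatorname{vol}(D+sA)/\log s$ has lower limit $\delta$ and upper limit $N/2$.

**Rational classes.** The oscillating classes of [FLT23] are irrational. They are endpoints of hyperbolic geodesics with infinitely many prescribed cusp excursions. Cartier divisors offer no such freedom, since up to automorphisms of $\mathbb C$ there are only countably many triples $(X,D,A)$ with $D$ Cartier. We know of no earlier Cartier divisor for which the two limits differ.

### 1.2. Growth of sections

The examples of [FLT23] also have oscillating $h^0(X,\lfloor mD\rfloor+A)$. For sufficiently ample $A$ this function is $O(m^{N-1})$, and if it is unbounded then it is at least $cm$ [Nak04, V.1.12]. In that case $\operatorname{vol}(D+sA)\ge cs^{N-1}$ as well [CP21]. So, outside the bounded case, all the exponents in question lie in $[1,N-1]$.

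### 1.3. The main result

Cartier divisors can oscillate across nearly this whole interval.

**Theorem 1.1 (Oscillation for Cartier divisors).** *There is an absolute constant $C$ with the following property. Let $N$ be an integer, let $1\le\alpha<\beta\le N-1$ be real numbers with $\beta-\alpha\ge C$, and put $\varepsilon=C/(\beta-\alpha)$. Then there are a smooth projective $N$-fold $X$ and an effective Cartier divisor $D$ with $\operatorname{vol}(D)=0$ such that, for every sufficiently ample $A$,*

$$\Big|\liminf_{s\downarrow0}\frac{\log\operatorname{vol}(D+sA)}{\log s}-\alpha\Big|\le\varepsilon,\qquad \Big|\limsup_{s\downarrow0}\frac{\log\operatorname{vol}(D+sA)}{\log s}-\beta\Big|\le\varepsilon,$$

$$\Big|\limsup_{m\to\infty}\frac{\log h^0(X,mD+A)}{\log m}-(N-\alpha)\Big|\le\varepsilon,\qquad \Big|\liminf_{m\to\infty}\frac{\log h^0(X,mD+A)}{\log m}-(N-\beta)\Big|\le\varepsilon.$$

Compared with [FLT23], the divisor is integral and the barrier $N/2$ is gone. On the other hand, our varieties are not Calabi–Yau, and the proof needs a very large dimension. By countability, some error term is unavoidable when $\alpha,\beta$ are arbitrary real numbers. That argument does not exclude the extreme pair, which we leave open.

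**Question 1.2.** Is there, for every $N\ge3$, a Cartier divisor on an $N$-fold whose exponents are exactly $1$ and $N-1$?

### 1.4. Numerical dimensions

Following [Nak04, V.2.5], let $\kappa_\sigma(D)$ and $\kappa_\sigma^-(D)$ be the largest integers $k$ for which $h^0(X,mD+A)/m^k$ has positive upper limit and positive lower limit, respectively. Let $\kappa_\sigma^+(D)$ be the least integer $k$ for which this ratio is bounded. Let $\nu_{\rm vol}(D)$ be the largest integer $k$ with $\operatorname{vol}(D+sA)\ge cs^{N-k}$ for some $c>0$ and all $s>0$.

**Corollary 1.3.** *For every large $N$ there is an effective Cartier divisor $D$ on a smooth projective $N$-fold with*

$$\kappa_\sigma^-(D)=\nu_{\rm vol}(D)=1,\qquad \kappa_\sigma(D)\ge N-2,\qquad \kappa_\sigma^+(D)=N-1 .$$

Fujino [Fuj20, Conjecture 1.4] conjectured that

$$h^0(X,\lfloor mm_0D\rfloor+A)\ge c\,m^{\kappa_\sigma(D)}\qquad(m\gg0)$$

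for suitable $m_0$, $c>0$ and $A$. This was disproved for $\mathbb R$-divisors in [FLT23]. The application to subadditivity that motivated it concerns Cartier divisors; see [Fuj20, Lemma 1.1].

**Corollary 1.4.** *Fujino's conjecture fails for Cartier divisors in every large dimension.*

### 1.5. Idea of proof

**Pinning an irrational class.** By Cutkosky's construction [Cut86], a line bundle on a split projective bundle records how a rational polytope meets the pseudoeffective cone of the base. We arrange for this intersection to single out a class that is very well approximable. On a blown-up abelian variety, such approximations play the role of the cusp excursions of [FLT23].

**Lacunary thresholds.** To single out a number $\xi$ we need both inequalities $z\le\xi$ and $z\ge\xi$. We obtain them on singular hypersurfaces of Wehler type, whose Vieta involutions are pseudo-automorphisms as in [CO15]. The threshold of the expanding eigenclass along a valuation is a series like the local canonical heights of [CS93]. We design the equation so that the orbit of the valuation runs two counters, which reach zero at the times $q^k$.

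Tropical Vieta involutions were studied in [Fil19, Jan23], and aperiodic orbits of valuations were used to produce transcendental invariants in [BDJ20].

**Amplification.** These steps give a weak oscillation in bounded dimension. We couple it to multiplicity bounds at very general points, derived from [EKL95], and thereby spread it over almost all of $[1,N-1]$.

## 2. Notation and the basic objects

**Outline of section.** We set up a language for pseudoeffectivity constraints and state three results from the literature.

### 2.1. Conventions

Line bundles are written additively, and pullbacks to blowups keep their names. The constants in $\lesssim$, $\asymp$ and $O(\cdot)$ may depend on all fixed data, including the integers $q$ and $n$ below, unless we call them absolute.

### 2.2. Systems

A *system* is a smooth projective variety $Z$ with line bundles $L_1,\dots,L_r$. Fix an ample $A$ on $Z$. A vector $y\in\mathbb R^r_{\ge0}$ is *$s$-feasible* if $\sum y_jL_j+sA$ is pseudoeffective. Changing $A$ only changes $s$ by a bounded factor.

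An exterior product of classes is pseudoeffective exactly when every factor is. So several systems can be imposed on the same variables by taking the product of their varieties.

### 2.3. Quadratic forms

Fix an elliptic curve $\mathcal E$. A real quadratic form in $g$ variables defines a translation-invariant $(1,1)$-form on $\mathcal E^g$, and hence a class in $N^1(\mathcal E^g)_{\mathbb R}$. We normalize so that, for $0\ne p\in\mathbb Z^g$, the form $(p\cdot y)^2$ is the class of the kernel of $p\colon\mathcal E^g\to\mathcal E$. Integral symmetric matrices then give integral classes. The class of a form is pseudoeffective exactly when the form is positive semidefinite.

### 2.4. Quoted results

**(F1)** On a smooth projective variety there is a line bundle $A_1$ such that $h^0(L+A_1)>0$ for every pseudoeffective line bundle $L$ [Nak04, V.1.4]; see also [Laz04, Corollary 11.2.13].

**(F2)** (Mahler's transference theorem [Cas59, Chapter VIII].) Suppose the dual of a positive definite form on $\mathbb R^g$ is at least $h$ on $\mathbb Z^g\setminus0$. Then the form is at most $C_g/h$ on $g$ linearly independent integer vectors.

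**(F3)** [EKL95, Theorem 3.1] Let $L$ be a nef $\mathbb Q$-divisor on a projective variety, and let $a>0$. Suppose that $L^j\cdot V\ge(ja)^j$ for all subvarieties $V$ of dimension $j\ge1$ not contained in a fixed proper closed subset. Then $L-aE$ is nef on the blowup of a very general point, where $E$ is the exceptional divisor.

## 3. Lacunary thresholds

**Outline of section.** We construct pseudoeffective thresholds that are combinations of two lacunary series with prescribed signs.

### 3.1. Setup

Let $\chi(x)=x^{200}-2(x^{199}+\dots+x)+1$, so that

$$(x-1)\chi(x)=x^{201}-3x^{200}+3x-1.$$

There is a root $\mu\in(2,3)$. By Rouché's theorem on $|x|=2$, it is simple and all other roots have modulus less than $2$. Since $\chi$ is reciprocal, $\mu$ is a unit and the conjugates of $\mu^{-1}$ have modulus at most $\mu$. For an integer $q\ge2$, put

$$K=\mathbb Q(\mu),\qquad d=[K:\mathbb Q]\le200,\qquad\lambda=\mu^{100},\qquad \xi_i=\sum_{\substack{k\ge0\\ k\equiv i \bmod 2}}\lambda^{-q^k}\quad(i=0,1).$$

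**Theorem 3.1 (Lacunary thresholds).** *Let $(e_0,e_1)\in\{0,1\}^2$. There are a smooth projective variety $Z$ of dimension $201$, a prime divisor $E$, a class $\Delta\in N^1(Z)\otimes K$, and a number*

$$\tau=\gamma+\gamma_0\xi_0+\gamma_1\xi_1\qquad(\gamma,\gamma_0,\gamma_1\in K)$$

*with the following properties.*

1. *$\gamma_i<0$ if $e_i=0$, and $\gamma_i>0$ if $e_i=1$.*
2. *$\Delta-\tau E$ is pseudoeffective.*
3. *Fix $A$ ample. If $a\le1$, $z\in\mathbb R$, $0<s\le1$, and $a\Delta-zE+sA$ is pseudoeffective, then $z\le a\tau+O(s^{1/4})$.*

### 3.2. Counters and clocks

Define two *counters* $a_0(T),a_1(T)\ge0$, for integers $T\ge1$, as follows. For $q^k\le T\le q^{k+1}$ and $i\equiv k \bmod 2$, set

$$a_i(T)=q(T-q^k),\qquad a_{1-i}(T)=q^{k+1}-T .$$

Let $\delta_i(T)$ be $1$ if $a_i(T)=0$, and $0$ otherwise. Thus $\delta_i(T)=1$ exactly when $T=q^k$ with $k\equiv i$. With $M=q+1$ we have

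$$a_i(T+1)+a_i(T-1)=2a_i(T)+M\delta_i(T)-M\delta_{1-i}(T)\qquad(T\ge2).\tag{3.1}$$

Define the *clock sequence* by $f_j=2^j$ for $0\le j\le18$ and $f_{j+19}=f_j+\dots+f_{j+18}$. By induction,

$$j+1\le f_j\le2^j,\qquad f_{j+1}-f_j\ge j+1,\qquad f_{j+20}=2f_{j+19}-f_j.\tag{3.2}$$

We will define rational functions $x_m$, $m\ge0$, of two kinds.

- The functions $x_{10j+\kappa}$ with $1\le\kappa\le9$ form the *$\kappa$-th clock*.
- The function $x_{10j}$ is a *counter variable*. Its *label* is $(T,i,k)$, where $j=10(T-1)+5i+k$ with $i\in\{0,1\}$ and $0\le k\le4$. It will hold the $k$-th copy of $a_i(T)$.

### 3.3. The hypersurface

Take affine coordinates $x_0,\dots,x_{199},c,t$ on $(\mathbb P^1)^{202}$, and fix an integer $J\ge1$, to be chosen in §3.6.

For $j<20$, let $x_{10j}$ have label $(T,i,k)$, so that $T\in\{1,2\}$. Write $y_{i',k'}$ for the coordinate with label $(3-T,i',k')$, and set

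$$\Pi_{i'}=(1-y_{i',0})(1-y_{i',1})(1-y_{i',2}),\qquad O_i=y_{i,4}-t^J(1+t^{e_i}),$$

$$g_j^+=y_{i,3}^{-1}\,O_i\,(\Pi_i+t^M)(\Pi_{1-i}+t^{2M}),\qquad g_j^-=y_{i,3}\,O_i\,(\Pi_i+t^{2M})(\Pi_{1-i}+t^{M}).$$

Now put

$$W=\sum_{\kappa=1}^9\Big(\prod_{j=0}^{19}x_{10j+\kappa}\Big)\Big(\sum_{j=0}^{19}x_{10j+\kappa}^{-2}\Big)+\sum_{j=0}^{19}x_{10j+1}\big(g_j^+x_{10j}+g_j^-x_{10j}^{-1}\big).$$

All exponents of the $x_i$ in $W$ lie in $\{-1,0,1\}$. Let $b=\deg_tW$. Let $\Theta=\Theta_0+c\Theta_1$ be a general complex linear combination of the monomials $x^\nu c^kt^l$ such that $0\le k\le1$, $0\le l\le b$, and $\nu\in\{-1,0,1\}^{200}$ has at most three entries different from $1$. Set

$$\Phi=W-c+\Theta .$$

The polynomial $F=x_0\cdots x_{199}\,\Phi$ defines a hypersurface $Y\subset(\mathbb P^1)^{202}$ of multidegree $(2,\dots,2,1,b)$.

**Lemma 3.2 (Vieta involutions).** *The variety $Y$ is normal and irreducible, with function field $\mathbb C(t,x_0,\dots,x_{199})$. For each $i$, the three coefficients of $F$ as a quadratic in $x_i$ have no common zero along a divisor of $Y$. The involution $\iota_i$ exchanging the two roots is an isomorphism in codimension one.*

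*Proof.* The monomials of $x_0\cdots x_{199}\Theta$ have common zeros only where at least four of the $x_i$ vanish. By Bertini's theorem $Y$ is smooth in codimension one, hence normal. It is ample, hence connected. The equation is linear in $c$, which gives the function field.

As $\Theta$ varies, the three coefficients move independently, by sections of linear systems on $(\mathbb P^1)^{201}$ whose base loci have codimension at least $3$. So for general $\Theta$ their common zero set has codimension at least $3$. Its preimage in $Y$ has codimension at least $2$. The rest of $Y$ is a finite normal double cover, on which $\iota_i$ is regular. ∎

Put $\psi_m=\iota_{m-1}\circ\dots\circ\iota_0$, with indices taken modulo $200$. For $m\le k<m+200$, define $x_k=\psi_m^*x_{k\bmod200}$; this does not depend on $m$. We call $x_m,\dots,x_{m+199}$ the *$m$-th window*.

Evaluate $\Phi$ on the $m$-th window, and let $\Phi_m^\pm$ be the coefficient of $x_m^{\pm1}$. Then

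$$x_mx_{m+200}=\Phi_m^-/\Phi_m^+.\tag{3.3}$$

Let $F_m=x_{m+1}\cdots x_{m+199}\Phi_m^+$ be the leading coefficient of the corresponding quadratic. Let $H_m$ be the polar divisor of $x_m$ on $Y$, and let $B=(c)_\infty+b\,(t)_\infty$. Apply Gauss's lemma to $F_m\cdot(x-x_m)(x-x_{m+200})$ along each prime divisor of $Y$. By Lemma 3.2 this gives

$$H_{m+200}=-H_m+2(H_{m+1}+\dots+H_{m+199})+B+\operatorname{div}F_m.\tag{3.4}$$

In particular every $H_m$ is an effective Cartier divisor.

### 3.4. The orbit of a valuation

Let $R$ be a large integer. Define weights by

$$w_{10j+\kappa}=Rf_j\quad(1\le\kappa\le9),\qquad w_{10j}=a_i(T)\quad\text{if $x_{10j}$ has label }(T,i,k).$$

Define rational functions $u_m$ by $x_m=t^{w_m}(1+t^Mu_m)$. Let $v$ be the $t$-adic valuation of $\mathbb C(Y)=\mathbb C(u_0,\dots,u_{199})(t)$. It is divisorial. We write $g\sim h$ if $v(g/h-1)\ge M$. Finally, put

$$o_i(a)=\begin{cases}a-J,&a<J,\\ e_i,&a=J,\\ 0,&a>J.\end{cases}$$

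**Proposition 3.3 (The valuation runs the counters).** *For $R$ large, $v(c)\ge0$ and the following hold for all $m$.*

1. *$x_m\sim t^{w_m}$.*
2. *If $m=10j+\kappa$ with $1\le\kappa\le9$, then $v(\Phi_m^+)=-Rf_j$. If $m=10j$ and $x_m$ has label $(T-1,i,k)$, then*
$$v(\Phi^+_m)=Rf_j-a_i(T)+M\delta_i(T)+2M\delta_{1-i}(T)+J+o_i(a_i(T)).$$
3. *$v$ is the $t$-adic valuation of $\mathbb C(u_m,\dots,u_{m+199})(t)$.*

*Proof.* We argue by induction. Assume (1) on the $m$-th window, and put $j=\lfloor m/10\rfloor$. The counters grow at most linearly. So there is $C_1$, independent of $R$ and $m$, such that every monomial in the counter variables of the window, with exponents in $\{-1,0,1\}$, has valuation at most $C_1(j+1)$ in absolute value. Enlarge $C_1$ so that $C_1(j+1)$ also bounds each such valuation plus $3M+J+1$, and take $R\ge2C_1+M$.

*The perturbation.* Every variable in the window has valuation in $[0,Rf_{j+20}]$. The product of the twenty variables of one clock has valuation at least $Rf_{j+20}$. In a monomial $x^\nu$ of $\Theta$, even after deleting $x_m$, at least five clocks appear in full and at most three exponents are negative. So its valuation is at least $2Rf_{j+20}$, with or without $x_m$.

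For $m=0$ we have $v(W)\ge0$. Hence $c=(W+\Theta_0)/(1-\Theta_1)$ satisfies $v(c)\ge0$. For every $m$, the contribution of $\Theta$ to $\Phi_m^\pm$ therefore has valuation at least $2Rf_{j+20}$. This is negligible in both cases below.

*A clock step.* Let $m=10j+\kappa$ with $\kappa\ge1$. The contribution of $W$ to $\Phi_m^-$ is

$$\prod_{i=1}^{19}x_{m+10i}\sim t^{Rf_{j+20}}.$$

Its contribution to $\Phi_m^+$ is this product times $\sum_{i=1}^{19}x_{m+10i}^{-2}$, plus, when $\kappa=1$, a term of valuation at least $-C_1(j+1)$. By (3.2), the summand $i=19$ dominates all others by at least $M$. Hence $\Phi_m^+\sim t^{-Rf_j}$, and (3.3) gives $x_{m+200}\sim t^{Rf_{j+20}}$.

*A counter step.* Let $x_m=x_{10j}$ have label $(T-1,i,k)$. On this window, $g^\pm=g^\pm_{j\bmod20}$ is evaluated on the counter variables of time $T$, so $y_{i',k'}\sim t^{a_{i'}(T)}$.

If $a_{i'}(T)=0$ then $v(\Pi_{i'})\ge3M$; otherwise $\Pi_{i'}$ is a unit. In both cases

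$$v(\Pi_{i'}+t^M)=M\delta_{i'}(T),\qquad\Pi_{i'}+t^{2M}\sim t^{M\delta_{i'}(T)}(\Pi_{i'}+t^M).$$

Since $M\ge2$, we also have $v(O_i)=J+o_i(a_i(T))$. In particular $v(x_{m+1}g^\pm)\le Rf_j+C_1(j+1)$.

Every other contribution of $W$ to $\Phi_m^\pm$ contains a later variable of the first clock. Its valuation is therefore at least $Rf_{j+1}-C_1(j+1)$. By (3.2) we get $\Phi_m^\pm\sim x_{m+1}g^\pm$, which gives (2). The factor $O_i$ cancels in $g^-/g^+$, so (3.1) and (3.3) give $x_{m+200}\sim t^{a_i(T+1)}$. This completes the induction.

*Part (3).* Take differentials over $\mathbb C(t)$. From $d\Phi=0$ we get

$$\frac{d\log x_m\wedge\dots\wedge d\log x_{m+199}}{\psi_m^*(\partial\Phi/\partial c)}=\pm\frac{dc\wedge d\log x_{m+1}\wedge\dots\wedge d\log x_{m+199}}{\Phi_m^+\,(x_m-x_{m+200})}.$$

The right side only changes sign when the two roots are exchanged. So the left side is independent of $m$ up to sign. Its denominator $\psi_m^*\Theta_1-1$ is a $v$-unit.

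By (1), all the $u_k$ are $v$-integral, and $d\log x_k=t^Mdu_k/(1+t^Mu_k)$. Thus the Jacobian of $u_m,\dots,u_{m+199}$ with respect to $u_0,\dots,u_{199}$ is a $v$-unit. The residues of $u_m,\dots,u_{m+199}$ are therefore algebraically independent, which is (3). ∎

### 3.5. The threshold

Let $\pi\colon Z\to Y$ be a projective resolution on which $v=\operatorname{ord}_E$ for a prime divisor $E$. The center of $v$ lies in the affine chart, and all clock coordinates vanish on it. So $E$ is exceptional, and it does not occur in the pullbacks of $H_0,\dots,H_{199},B$. Put

$$\phi_m=v(F_m)=w_{m+1}+\dots+w_{m+199}+v(\Phi_m^+).\tag{3.5}$$

Since $F_m$ is a polynomial in $v$-integral functions, $0\le\phi_m\lesssim2^{m/10}$. Define

$$\tau_m=\sum_{k<m}\mu^{-k-1}\phi_k,\qquad\tau=\lim_{m\to\infty}\tau_m.$$

Let $\kappa_0=-1/\mu$ and $\kappa_i=(\kappa_{i-1}+2)/\mu$. Then $\kappa_i>0$ for $i\ge1$, and $\kappa_{199}=1$ because $\chi(\mu)=0$. Set

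$$\Delta_m=\sum_{i=0}^{199}\kappa_iH_{m+i}+\frac{B}{\mu-1},\qquad\Delta=[\pi^*\Delta_0].$$

Equation (3.4) gives $\Delta_{m+1}=\mu\Delta_m+\operatorname{div}F_m$. Hence

$$\mu^{-m}\Delta_m=\Delta_0+\sum_{k<m}\mu^{-k-1}\operatorname{div}F_k.\tag{3.6}$$

*Proof of Theorem 3.1(2).* The classes $\mathbf h_m=[\pi^*H_m-\operatorname{ord}_E(\pi^*H_m)E]$ are effective. By (3.4) they satisfy the linear recurrence with characteristic polynomial $\chi$ and inhomogeneous term $[\pi^*B]-\phi_m[E]=O(2^{m/10})$. So $\mu^{-m}\mathbf h_m$ converges to a pseudoeffective class $\mathbf h$. By (3.6),

$$\mu^{-m}\Big(\sum_i\kappa_i\mathbf h_{m+i}+\frac{[\pi^*B]}{\mu-1}\Big)=\Delta-\tau_mE .$$

In the limit, $\Delta-\tau E=(\sum_i\kappa_i\mu^i)\mathbf h$, and the scalar is positive. ∎

*Proof of Theorem 3.1(3).* Adding $(1-a)(\Delta-\tau E)$ reduces the claim to $a=1$. The divisor $A_0=H_0+\dots+H_{199}+B$ is ample on $Y$. So $\pi^*(\Delta_0+CsA_0)-zE$ is big for a fixed $C$. Hence there is a formal product $h$ of real powers of rational functions with

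$$\Gamma:=\Delta_0+CsA_0+\operatorname{div}h\ge0,\qquad v(h)\ge z .$$

We rewrite $\Gamma$ in the $m$-th window. For $\Delta_0$ use (3.6). For $A_0$, eliminate $H_0,\dots,H_{m-1}$ successively by (3.4). This recursion has spectral radius $\mu<3$, so its coefficients are $O(3^m)$. We obtain

$$\Gamma=\Gamma_m+\operatorname{div}h_m,\qquad v(h_m)=v(h)-\tau_m+O(s\,3^m2^{m/10}),$$

where $\Gamma_m$ is a combination of $H_m,\dots,H_{m+199},B$ with coefficients $O(2^{-m}+s3^m)$.

By Lemma 3.2, $\psi_{m*}\Gamma$ is an effective $\mathbb R$-Cartier divisor on the copy of $Y$ whose coordinates are the $m$-th window. Restrict it to the rational curve, parametrized by $t$, on which $u_m,\dots,u_{m+199}$ are general constants. All coordinates, including $c$, have degree $O(2^{m/10})$ on this curve, and they are finite at $t=0$.

By Proposition 3.3(3), the restricted divisor has multiplicity $v(h_m)$ at $t=0$. This is at most its degree, so

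$$z\le\tau+O\big((2^{-m}+s3^m)2^{m/10}\big).$$

Choose $m$ with $6^{-m}\asymp s$. The error is then $O(2^{-9m/10})=O(s^{1/4})$. ∎

### 3.6. Summing the series

It remains to put $\tau$ in the stated form and prove Theorem 3.1(1). Insert Proposition 3.3(2) into (3.5). Apart from geometric series and the terms $o_i$, three kinds of sums occur.

- The sum $\sum_jf_j\mu^{-10j}$ lies in $K$, by the recurrence for $f_j$.
- The sum $\sum_T\delta_i(T)\lambda^{-T}$ equals $\xi_i$.
- By (3.1), $(\lambda+\lambda^{-1}-2)\sum_Ta_i(T)\lambda^{-T}$ lies in $M(\xi_i-\xi_{1-i})+K$.

Changing finitely many terms changes a sum by an element of $K$. Hence

$$\tau\in K+\sum_{i=0,1}\Big(\gamma_i'\xi_i+c_i\sum_To_i(a_i(T))\lambda^{-T}\Big),$$

where $\gamma_i',c_i\in K$ do not depend on $J$ or $R$, and $c_i>0$.

Apart from finitely many $T$, the last sum is supported near the times $q^k$ with $k\equiv i$. There $a_i(q^k-j)=j$ and $a_i(q^k+j)=qj$. So the sum lies in $\vartheta_i\xi_i+K$, where

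$$\vartheta_i=e_i\lambda^J-\sum_{j=1}^Jj\lambda^{J-j}+\sum_{j\ge1}o_i(qj)\lambda^{-j}\in K.$$

The final sum has absolute value at most $J$. Thus $\vartheta_i\le-\lambda^{J-1}+J$ if $e_i=0$, and $\vartheta_i\ge\frac12\lambda^J-J$ if $e_i=1$. For $J$ large, $\gamma_i=\gamma_i'+c_i\vartheta_i$ has the required sign. This completes the proof of Theorem 3.1. ∎

## 4. An oscillating system

**Outline of section.** We use Theorem 3.1 to build a system of bounded size whose threshold oscillates.

For a system and $a,b>0$, put

$$U(a,b)=\max\Big\{y_1:\ y\text{ is $b$-feasible},\ \sum y_j\le a\Big\},\qquad u(s)=U(1,s).$$

The function $U$ is positive, concave, nondecreasing in each variable, and homogeneous of degree one.

**Theorem 4.1 (Weak oscillation).** *Let $r_0=5000$. For every $q\ge30$ there is a system $(Z_0;L_1,\dots,L_r)$ with $r,\dim Z_0\le r_0$ and*

$$\liminf_{s\downarrow0}\frac{\log u(s)}{\log s}\le\frac1{q^2},\qquad\limsup_{s\downarrow0}\frac{\log u(s)}{\log s}\ge\frac1{r_0}.$$

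### 4.1. Pinning a ray

Let $\omega\in\mathbb R^r_{>0}$ with $\omega_1=1$. We say that a system *pins $\omega$ with exponent $\epsilon$* if $\omega$ is $0$-feasible and every $s$-feasible $y\in[0,1]^r$, for $0<s\le1$, satisfies $y=y_1\omega+O(s^\epsilon)$.

The first step is the standard use of moment matrices to isolate real roots; compare [LLR08].

**Lemma 4.2.** *A system of dimension $2d$ pins $(1,\mu,\dots,\mu^{d-1})$ with exponent $1$.*

*Proof.* Regard the variables as the values of a linear functional $\ell$ on $K\otimes\mathbb R$ at the basis $1,\mu,\dots,\mu^{d-1}$. Using §2.3, require the forms $g\mapsto\ell(g^2)$ and $g\mapsto\ell((\mu-2)g^2)$ to be positive semidefinite. The given real embedding of $K$ satisfies both conditions.

If $\ell$ is $s$-feasible, both forms are at least $-O(s)|g|^2$. On a complex factor of $K\otimes\mathbb R$ every element is a square, so $\ell=O(s)$ there. On a real factor other than the given one, $\mu-2$ is negative, so again $\ell=O(s)$. ∎

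**Lemma 4.3.** *A system of dimension $6d+804$ pins $(\mu^j,\xi_0\mu^j,\xi_1\mu^j)_{0\le j<d}$ with exponent $1/4$.*

*Proof.* Take three copies of the system of Lemma 4.2, with first variables $a,z_0,z_1$. For each of the four choices of $(e_0,e_1)$ in Theorem 3.1, consider the class

$$a\Delta-(\gamma a+\gamma_0z_0+\gamma_1z_1)E .$$

Expand its coefficients in the basis $\mu^j$. Replace $\mu^ja$, $\mu^jz_0$ and $\mu^jz_1$ by the corresponding variables, and clear denominators. Impose the resulting four systems.

The stated vector is $0$-feasible by Theorem 3.1(2). At an $s$-feasible point, the replacement changes each class by $O(s)$. So Theorem 3.1(3) gives

$$\gamma_0(z_0-\xi_0a)+\gamma_1(z_1-\xi_1a)\le O(s^{1/4}).$$

The four vectors $(\gamma_0,\gamma_1)$ lie in the four open quadrants. Therefore $z_i=\xi_ia+O(s^{1/4})$. ∎

### 4.2. A blown-up abelian variety

Let $\theta=(\theta_0,\dots,\theta_d)=(1,\mu,\dots,\mu^{d-1},\xi_0)$, and define quadratic forms

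$$Q(y)=\sum_{j=1}^d(y_j-\theta_jy_0)^2,\qquad I(y)=|y|^2.$$

Blow up the origin of $\mathcal E^{d+1}$, with exceptional divisor $E$. Let $\rho(s)$ be the largest $z$ for which $Q+sI-zE$ is pseudoeffective. Note that $\rho(Cs)\le C\rho(s)$ for $C\ge1$.

**Lemma 4.4.** *For $q\ge30$, the ratio $\log\rho(s)/\log s$ has lower limit at most $q^{-2}$ and upper limit at least $1/(4d+1)$.*

*Proof.* Put $n_k=q^{2k}$ and $\xi^{(k)}=\sum_{j\le k}\lambda^{-n_j}\in\mathbb Z[\mu]$. The conjugates of $\xi^{(k)}$ are $O(\lambda^{n_k})$, and

$$\lambda^{-n_{k+1}}\le\xi_0-\xi^{(k)}\le2\lambda^{-n_{k+1}}.$$

*Large values.* Write $\xi_0-\xi^{(k)}=p\cdot\theta$ with $p\in\mathbb Z^{d+1}$ and $|p|\lesssim\lambda^{n_k}$. For $s=4\lambda^{-2n_{k+1}}$, the Cauchy–Schwarz inequality gives

$$(p\cdot y)^2\le2|p|^2(Q+sI)(y).$$

The kernel of $p$ passes through the origin. So $\rho(s)\ge1/(2|p|^2)\gtrsim s^{1/q^2}$.

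*Small values.* Put $H=\lambda^{n_{k+1}/(4d)}$. Then $H\ge\lambda^{n_k}$, because $q^2\ge4d$. We claim that for large $k$,

$$p\in\mathbb Z^{d+1},\quad 0<|p|\le H\quad\Longrightarrow\quad|p\cdot\theta|\ge H^{-4d}.$$

Indeed, $p\cdot\theta=\zeta+p_d(\xi_0-\xi^{(k)})$, where $\zeta\in\mathbb Z[\mu]$ has conjugates $O(H^2)$. If $\zeta\ne0$, taking its norm gives $|\zeta|\gtrsim H^{2-2d}$, while the other term is $O(H^{1-4d})$. If $\zeta=0$, then $p_d\ne0$, and the other term has size at least $H^{-4d}$. This proves the claim.

Take $s=H^{-8d-2}$. The dual of $Q+sy_0^2$ is $(p\cdot\theta)^2/s+\sum_{j\ge1}p_j^2$. By the claim, it is $\gtrsim H^2$ on nonzero integer vectors. Also $Q+sI\lesssim Q+sy_0^2$. So (F2) gives $d+1$ independent integer vectors on which $Q+sI\lesssim H^{-2}$.

These vectors define an isogeny of $\mathcal E^{d+1}$ that pulls $Q+sI$ back to a class of size $O(H^{-2})$. An isogeny preserves multiplicities at the origin. The multiplicity of an effective divisor is at most a constant times its degree. Hence $\rho(s)\lesssim H^{-2}=s^{1/(4d+1)}$. ∎

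### 4.3. Proof of Theorem 4.1

Combine two copies of the system of Lemma 4.3, using the variable $z_0$ of the first as the variable $a$ of the second. The result pins, with exponent $1/4$, a vector $\omega\in\mathbb R^{6d-1}$ whose coordinates include $1,\mu,\dots,\mu^{d-1},\xi_0,\xi_0^2$.

The entries of $Q$ are integer combinations of these numbers. So there is an integral linear family of forms $y\mapsto Q_y$ with $Q_\omega=Q$. Add a variable $z$, listed first, and impose the class $Q_y-zE$ on the blowup of $\mathcal E^{d+1}$. The total system has $6d$ variables and dimension $13d+1609$.

For a small fixed $\eta>0$, the vector $\eta\,(\rho(s),\omega)$ is $s$-feasible and has coordinate sum at most $1$. Conversely, at any $s$-feasible point with coordinate sum at most $1$, we have $Q_y=aQ+O(s^{1/4})$ with $a\le1$. Hence

$$\rho(s)\lesssim u(s)\lesssim\rho(s^{1/4}).$$

Now apply Lemma 4.4, noting that $4(4d+1)\le r_0$. ∎

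## 5. Multiplicities at a very general point

**Outline of section.** We realize the geometric means with weights $1/n$ and $1-1/n$ as thresholds of integral classes.

**Proposition 5.1 (Geometric means).** *Let $n\ge3$ and $k\in\{1,n-1\}$. There are a smooth projective $n$-fold $S_k$, an effective nef divisor $P\not\equiv0$, an ample divisor $A$, and a one-point blowup $\widetilde S_k$ with exceptional divisor $E$, with the following property. For integers $x,w\ge0$ and $z\ge1$, put*

$$G=(x+z)^{k/n}z^{1-k/n},\qquad h=h^0(\widetilde S_k,\,xP+zA-wE).$$

*Then $h\lesssim G^n$. Moreover, for fixed $c,C>0$, we have $h=0$ if $w>CG$, and $h\gtrsim G^n$ if $w\le cG$.*

*Proof.* Let $B$ be a simple abelian variety of dimension $n-k$. Choose $\mathbb Z$-independent $\mathcal M_1,\dots,\mathcal M_k\in\operatorname{Pic}^0(B)$, and set

$$S_k=\mathbb P(\mathcal O\oplus\mathcal M_1\oplus\dots\oplus\mathcal M_k),\qquad P=\mathcal O(1).$$

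Let $\partial S_k$ be the union of the coordinate hyperplanes. Each of them is numerically equivalent to $P$. In flat unitary trivializations, $P$ is represented by the pullback $\varpi$ of the Fubini–Study form. So $P$ is nef, $P^k\ne0$ and $P^{k+1}=0$.

For $A$ sufficiently ample, Kodaira vanishing and Riemann–Roch give $h^0(xP+zA)\asymp G^n$. Indeed, the Hilbert polynomial has degree at most $k$ in $x$, so its lower order terms are $O(G^n/z)$. Vanishing to order $w$ imposes at most $w^n$ conditions. This proves everything except the vanishing of $h$.

We claim that for every subvariety $V\not\subset\partial S_k$ of dimension $j\ge1$,

$$(P+\sigma A)^j\cdot V\ge\sigma^{j(1-k/n)}\qquad(0<\sigma\le1).\tag{5.1}$$

This is clear for $j=n$, so assume $j<n$.

*The case $k=1$.* It suffices to show that $P\cdot A^{j-1}\cdot V>0$. Otherwise some curve $\Gamma\not\subset\partial S_1$ has $P\cdot\Gamma=0$. It then misses both coordinate sections, so $\mathcal M_1$ is trivial on its normalization $\widetilde\Gamma$. The image of $\Gamma$ generates the simple abelian variety $B$. Hence $\operatorname{Pic}^0(B)\to\operatorname{Pic}^0(\widetilde\Gamma)$ has finite kernel, a contradiction.

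*The case $k=n-1$.* It suffices to show that $P^j\cdot V>0$. Otherwise $V$ is tangent to the kernel of $\varpi$, so it is a union of leaves of the flat connection. The holonomy group is Zariski dense in $(\mathbb C^*)^k$, because the $\mathcal M_i$ are independent. Hence $V=S_k$, a contradiction.

By (5.1) and (F3), if the blown-up point is very general then $P+\sigma A-\frac1n\sigma^{1-k/n}E$ is nef for all rational $\sigma\in(0,1]$. Intersect its $(n-1)$-st power with a pseudoeffective class $P+\sigma A-w'E$. Since $(P+\sigma A)^n\lesssim\sigma^{n-k}$, we get $w'\lesssim\sigma^{1-k/n}$. If $h\neq0$, this applies with $\sigma=z/(x+z)$ and $w'=w/(x+z)$, and gives $w\lesssim G$. ∎

## 6. From thresholds to sections

**Outline of section.** We combine Theorem 4.1 and Proposition 5.1 in one projective bundle, count its sections, and deduce the results of the introduction.

### 6.1. Amplifying the oscillation

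Fix $n\ge r_0$, and take the system of Theorem 4.1 with $q=n^2$. For $0<s\le1$, put

$$g_s(z)=U\big(z^{-1/n^3},(s/z)^{1/n}\big).$$

This function is continuous, and $g_s(Cz)\le C^{-1/n^3}g_s(z)$ for $C\ge1$. So there is a unique $\bar z=\bar z(s)$ with $g_s(\bar z)=1$, and

$$g_s(z)\gtrsim1\quad\Longrightarrow\quad z\lesssim\bar z.\tag{6.1}$$

We have $g_s(1)\le1$, $g_s(s)\ge U(1,1)$ and $g_s\le2g_{s/2}$. It follows that

$$s\lesssim\bar z(s)\le1,\qquad \bar z(s)\asymp\bar z(s/2),\tag{6.2}$$

and $\bar z$ is nondecreasing. Set

$$\bar x_i=\bar z^{\,1-n^{-i}}\quad(0\le i\le3),\qquad\bar w=\bar z^{\,1-1/n}s^{1/n}.$$

Then $U(\bar x_3,\bar w)=\bar z$ and $s\lesssim\bar w\lesssim\bar z\le\bar x_i\le1$.

**Lemma 6.1.** *As $s\downarrow0$, the ratio $\log\bar z(s)/\log s$ has lower limit in $[0,n^{-2}]$ and upper limit in $[1-r_0n^{-2},1]$.*

*Proof.* The outer bounds follow from (6.2). Given $0<\sigma<1$, write $u(\sigma)=\sigma^e$ with $e\ge0$. Put $z=u(\sigma)^{n^3}$ and $s=\sigma^nz^{1-1/n^2}$. Then $g_s(z)=1$, so

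$$\frac{\log\bar z(s)}{\log s}=\frac{n^2e}{1+(n^2-1)e}.$$

The right side increases with $e$. It is at most $n^{-2}$ at $e=n^{-4}$, and at least $1-r_0n^{-2}$ at $e=1/r_0$. Since $s\to0$ as $\sigma\to0$, Theorem 4.1 gives the claim. ∎

### 6.2. The variety

Let $Z=\widetilde S_1^{\,3}\times\widetilde S_{n-1}\times Z_0$. For integers $x_0,x_1,x_2,w,y_1,\dots,y_r,l$, abbreviate

$$z=y_1,\qquad x_3=y_1+\dots+y_r.$$

Let $\Lambda$ be the exterior product of the five line bundles

$$x_{i-1}P+(z+l)A-x_iE\ \ (i=1,2,3),\qquad zP+lA-wE,\qquad\sum y_jL_j+(w+l)A.\tag{6.3}$$

It depends linearly on the variables. Let $B_0$ be the coefficient of $x_0$; it is effective, nef and numerically nonzero. Let $B$ be the coefficient of $l$; it is big.

Choose integers $M_0,M_1,M_2\ge0$. Let $\mathcal V$ be the direct sum of $\mathcal O_Z$ and the coefficients of $x_1,x_2,w,y_1,\dots,y_r$. In this sum the coefficients of $y_1$, $x_1$ and $w$ are taken $1+M_0$, $1+M_1$ and $1+M_2$ times, respectively. Define

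$$\pi\colon X=\mathbb P(\mathcal V)\to Z,\qquad D=\mathcal O(1)+\pi^*B_0 ,$$

with the convention $\pi_*\mathcal O(1)=\mathcal V$. Then $D$ is effective, and $X$ has dimension

$$N=4n+\dim Z_0+r+3+M_0+M_1+M_2.\tag{6.4}$$

Decomposing $\operatorname{Sym}^m\mathcal V$ gives

$$h^0(X,mD+l\pi^*B)=\sum\binom{z+M_0}{M_0}\binom{x_1+M_1}{M_1}\binom{w+M_2}{M_2}\,h^0(Z,\Lambda).\tag{6.5}$$

Here $x_0=m$, and the sum is over nonnegative integers $x_1,x_2,w,y_j$ with $x_1+x_2+x_3+w\le m$.

### 6.3. Counting sections

**Proposition 6.2 (Section count).** *There is $l_0$ such that, for $l_0\le l\le m$ and $s=l/m$,*

$$\Psi\,\bar w^{\,r+\dim Z_0}\ \lesssim\ \frac{h^0(X,mD+l\pi^*B)}{m^N}\ \lesssim\ \Psi\,\bar x_3^{\,r+\dim Z_0},$$

*where $\Psi=s\,\bar z^{\,4n-4+M_0}\,\bar x_1^{\,2+M_1}\,\bar x_2^{\,2}\,\bar w^{\,1+M_2}$.*

*Proof.* Divide all variables by $m$ and keep their names. Thus $x_0=1$, and $l$ becomes $s$.

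*Upper bound.* Consider a nonzero term of (6.5). Proposition 5.1, applied successively to the first four factors of (6.3), gives

$$x_i\lesssim(z+s)^{1-n^{-i}}\quad(i=1,2,3),\qquad w+s\lesssim(z+s)^{1-1/n}s^{1/n}.$$

If $z\ge s$, the last factor gives $z\le U(x_3,w+s)$, and hence $g_s(z)\gtrsim1$. By (6.1) and (6.2), $z+s\lesssim\bar z$ in all cases. So $x_i\lesssim\bar x_i$ and $w\lesssim\bar w$.

Since $ms\ge1$, we obtain the following bounds, each up to a constant and the appropriate power of $m$.

- The number of nonzero terms is at most $\bar x_1\bar x_2\bar w\,\bar x_3^{\,r}$.
- The product of binomial coefficients is at most $\bar z^{M_0}\bar x_1^{M_1}\bar w^{M_2}$.
- The five factors of $h^0(Z,\Lambda)$ are at most $\bar x_{i-1}\bar z^{\,n-1}$ for $i=1,2,3$, then $s\bar z^{\,n-1}$, and finally $\bar x_3^{\,\dim Z_0}$.

By (6.4) the powers of $m$ multiply to $m^N$. This gives the upper bound.

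*Lower bound.* Choose a $\bar w$-feasible $y^*$ with $y_1^*=\bar z$ and $\sum y_j^*\le\bar x_3$. Let $\eta>0$ be a small constant, and put $\eta_i=\eta^{1-(2n)^{-i}}$. Consider the box

$$\eta_i\bar x_i\le x_i\le2\eta_i\bar x_i\ \ (i=1,2),\qquad3\eta\bar w\le w\le4\eta\bar w,\qquad0\le y_j-\eta y_j^*\le\eta^2\bar w .$$

For small $\eta$, its points satisfy $z\ge\eta\bar z$, $x_3\le2\eta_3\bar x_3$ and $x_1+x_2+x_3+w\le1$. Moreover,

$$\frac{x_i}{x_{i-1}^{1/n}z^{1-1/n}}\le2\eta^{(2n)^{-i}}\quad(i=1,2,3),\qquad\frac{w}{z^{1-1/n}s^{1/n}}\le4\eta^{1/n}.$$

So the lower bound of Proposition 5.1 applies to the first four factors of (6.3).

The last factor equals

$$\eta\Big(\sum y_j^*L_j+\bar wA\Big)+(w+s-\eta\bar w)A+O(\eta^2\bar w).$$

It stays pseudoeffective after subtracting $\eta\bar wA$. Now fix $\eta$, and recall that $m\bar w\gtrsim l$. By (F1), for $l_0$ large the corresponding line bundle has $\gtrsim(m\bar w)^{\dim Z_0}$ sections.

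Every side of the box has length $\gtrsim s$. So for $l_0$ large the box contains $\gtrsim m^{r+3}\bar x_1\bar x_2\bar w^{\,r+1}$ points of $\frac1m\mathbb Z^{r+3}$. Summing (6.5) over these points gives the lower bound. ∎

### 6.4. Proof of Theorem 1.1

**Reduction.** Replace $(X,D)$ by $(X\times\mathbb P^a\times\mathbb P^b,\ D\boxtimes\mathcal O\boxtimes\mathcal O(1))$. Up to constants, this multiplies $\operatorname{vol}(D+sA)$ by $s^a$ and $h^0(mD+A)$ by $m^b$. Taking $a=\lfloor\alpha-1\rfloor$ and $b=\lfloor N-1-\beta\rfloor$, we may therefore assume that

$$1\le\alpha<2,\qquad N-2<\beta\le N-1.$$

This reduction does not change $\beta-\alpha$.

**Choice of parameters.** Put

$$n=\lfloor N/10\rfloor,\qquad M_1=\lfloor n(N-1-\beta)\rfloor,\qquad M_2=\lfloor n(\alpha-1)\rfloor.$$

If $C$ is large then $n\ge r_0$, and (6.4) determines an integer $M_0\ge0$. The numbers $\alpha'=1+M_2/n$ and $\beta'=N-1-M_1/n$ are within $1/n$ of $\alpha$ and $\beta$.

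In Proposition 6.2, write out $\bar x_1^{M_1}$ and $\bar w^{M_2}$ in terms of $\bar z$ and $s$. At most $C_0=2r_0+5$ other factors $\bar x_i$ or $\bar w$ remain. Up to constants, each lies between $\bar zs^{1/n}$ and $\bar zs^{-1/n}$. Hence

$$s^{C_0/n}\ \lesssim\ \frac{h^0(X,mD+l\pi^*B)}{m^N\,s^{\alpha'}\,\bar z(s)^{\beta'-\alpha'}}\ \lesssim\ s^{-C_0/n}.\tag{6.6}$$

**Passing to an ample divisor.** Let $m\to\infty$ with $s$ rational and fixed. Then (6.6) gives the same bounds for $\operatorname{vol}(D+s\pi^*B)$ in place of $h^0/m^N$. By monotonicity and (6.2), they hold for all real $s\in(0,1]$. In particular $D+\pi^*B$ is big.

Let $A$ be ample with $A-l_0\pi^*B$ effective. Choose $l_1\ge l_0$ such that $l_1(D+\pi^*B)-A$ is effective. Then

$$h^0(mD+l_0\pi^*B)\le h^0(mD+A)\le h^0\big((m+l_1)D+l_1\pi^*B\big),$$

and the analogous inequalities hold for volumes. By (6.2), the bounds (6.6) therefore hold for $\operatorname{vol}(D+sA)$, and also for $h^0(mD+A)/m^N$ with $s=1/m$.

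**The limits.** We have $0\le\beta'-\alpha'\le11n$. By Lemma 6.1, the function

$$\frac{\log\big(s^{\alpha'}\bar z^{\,\beta'-\alpha'}\big)}{\log s}=\alpha'+(\beta'-\alpha')\frac{\log\bar z}{\log s}$$

has lower limit within $11/n$ of $\alpha'$ and upper limit within $11r_0/n$ of $\beta'$. By (6.2), restricting to $s=1/m$ does not change these limits.

So each of the four limits in Theorem 1.1 is within $(C_0+11r_0+1)/n$ of its stated value. The numerator is absolute, and $n\ge(\beta-\alpha)/11$. Finally, for $C$ large we have $C_0/n<1$, so the upper bound gives $\operatorname{vol}(D)=0$. ∎

### 6.5. Numerical dimensions

*Proof of Corollary 1.3.* Take $\alpha=1$ and $\beta=N-1$, with $N$ so large that $\varepsilon<1$. Theorem 1.1 gives

$$\kappa_\sigma^-(D)\le1,\qquad\nu_{\rm vol}(D)\le1,\qquad\kappa_\sigma(D)\ge N-2,\qquad\kappa_\sigma^+(D)\ge N-1.$$

Since $D$ is not big and $h^0(mD+A)$ is unbounded, the bounds recalled in §1.2 give $\kappa_\sigma^+(D)\le N-1$ and $\kappa_\sigma^-(D)\ge1$. Also $D-\pi^*B_0$ is effective, so

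$$\operatorname{vol}(D+sA)\ge(\pi^*B_0+sA)^N\gtrsim s^{N-1}.$$

Hence $\nu_{\rm vol}(D)\ge1$. ∎

*Proof of Corollary 1.4.* Take $D$ as in Corollary 1.3, and suppose the conjectured inequality holds. We may enlarge $A$. Since $D$ is effective, $h^0(mD+A)$ is nondecreasing in $m$. The inequality along multiples of $m_0$ then gives $h^0(mD+A)\gtrsim m^{N-2}$ for all large $m$. This contradicts $\kappa_\sigma^-(D)=1$. ∎
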